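\documentclass{article}
\usepackage{amssymb}
\usepackage{amsmath}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{rem}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\K}{\mathbb K}
\newcommand{\G}{\mathcal G}
\def\qed{{\hfill{\vrule height5pt width3pt depth0pt}\medskip}}

\begin{document}
\begin{center}
{\LARGE Generic homoclinic tangencies at every level of entropy for the H\'enon map and for the forced damped pendulum}
\vskip 0.5cm
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that in a real analytic one-parameter family of diffeomorphisms of a closed surface, quadratic homoclinic tangencies which unfold generically accumulate at every parameter where the topological entropy is not locally constant. No condition on the eigenvalues is needed. The result extends to the forced damped pendulum and to the H\'enon family with any fixed $b\neq0$. In the latter family every periodic point of the horseshoe acquires such tangencies. For the complex H\'enon family with fixed $b\ne0$, they accumulate at every homoclinic tangency.
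\end{abstract}

\section{Introduction}

The purpose of this paper is to show that in analytic families a quadratic homoclinic tangency which unfolds generically, a \emph{generic tangency} for short, can be detected from topological information alone. Such a tangency is the standard hypothesis of homoclinic bifurcation theory. For a dissipative saddle, for instance, it yields parameters with infinitely many sinks \cite{R}.

Our starting point is the work of Wilczak and Zgliczy\'nski \cite{WZ}, which followed that of Arai and Mischaikow \cite{AM}. With computer assistance they found a generic tangency of one fixed point of the H\'enon map
\begin{equation}\label{eq:henon}
H_{a,b}(x,y)=(a-x^2+by,x)
\end{equation}
for $b$ near $-0.3$, and another for the forced damped pendulum with damping $\beta\approx0.2471$. More is known about the boundary of the H\'enon horseshoe locus. Bedford and Smillie proved that a quadratic tangency occurs there \cite{BS1} and that it unfolds generically for small $|b|$ \cite{BS2}. Arai and Ishii \cite{AI}, using a computer, showed for all $b\ne0$ that this boundary is an analytic graph carrying a single orbit of tangency, homoclinic for one sign of $b$ and heteroclinic for the other; see also \cite{AIT}.

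The closest general results are those of Takens \cite{T} and Dujardin \cite{D}. They obtain generic tangencies near a degenerate one, in real analytic and in holomorphic families, respectively. Both impose a condition on the eigenvalues of the saddle which excludes area preserving families. In another direction, Pujals and Sambarino \cite{PS} proved that a smooth surface diffeomorphism at which the entropy is not locally constant is a $C^1$-limit of maps with homoclinic tangencies. Their perturbations do not stay in a given family.

We remove the condition on the eigenvalues (Theorem~\ref{thm:birth}). We then prove that any variation of entropy forces generic tangencies in the family itself (Theorem~\ref{thm:entropy}). For the family $a\mapsto H_{a,b}$ with \emph{any} fixed $b\neq0$, including $b=\pm1$, we obtain the following without a computer (Theorems~\ref{thm:henon} and~\ref{thm:complex}).
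\begin{itemize}
\item The entropies of the maps with a generic tangency are dense in $[0,\log2]$.
\item Every periodic point of the horseshoe, in particular each fixed point, has a generic tangency for infinitely many real $a$.
\item If $a$ is allowed to be complex, every homoclinic tangency of every saddle is accumulated by generic tangencies of the same saddle.
\end{itemize}
For the pendulum we find generic tangencies at a dense set of entropy levels in $[0,\log 3]$ (Theorem~\ref{thm:pendulum}).

The idea of choosing a tangency of least order and studying the slopes of nearby stable leaves comes from \cite{T,D}. The new step is a comparison of two sequences of leaves, in which the resonant term cancels. Combining the order of points on invariant curves with Yomdin's estimates is in the spirit of \cite{BCS}.

The paper is organized as follows. Section~\ref{sec:local} contains definitions and local estimates. In Section~\ref{sec:slopes} we reduce the order of a tangency to two. Section~\ref{sec:how} gives the topological criteria, and Sections~\ref{sec:henon} and~\ref{sec:pendulum} apply them to the two systems.

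\section{Homoclinic tangency and the passage near the saddle}\label{sec:local}

\subsection{Basic notation}

Let $\K=\R$ or $\C$. We consider diffeomorphisms $f_a$ of a two-dimensional $\K$-analytic manifold $M$, with $a$ in an open subset of $\K$ and $f_a(z)$ analytic in $(a,z)$. A \emph{saddle} $p$ is a hyperbolic periodic point with one-dimensional stable and unstable manifolds. The same letter denotes its continuation in $a$. Its \emph{homoclinic points} are the points of $W^u(p)\cap W^s(p)\setminus\{p\}$. Passing to an iterate, we assume in the proofs that $p$ is fixed, with eigenvalues $|\lambda|>1>|\mu|$, and that $\lambda,\mu>0$ if $\K=\R$.

Suppose that the manifolds are tangent at a homoclinic point for $a=a_0$. Choose $a$-dependent analytic coordinates in which the stable arc is $\{x=0\}$ and the point is $(0,v)$. The unstable arc is then a graph $x=\varphi(a,y)$ with $\varphi=\varphi_y=0$ at $(a_0,v)$.

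\begin{definition}
The \emph{order} $k\ge2$ of the tangency is the order of the zero of $\varphi(a_0,\cdot)$ at $v$. The tangency is a \emph{fold} if $\varphi_a(a_0,v)\neq0$, $k<\infty$ and, when $\K=\R$, $k$ is even. A fold of order $2$ is a \emph{generic tangency}. We write $\G(p)$ for the set of parameters at which $p$ has a generic tangency, and $\G$ for the union of these sets over all saddles.
\end{definition}

These notions do not depend on the coordinates and are unchanged when $f_a$ is replaced by $f_a^{-1}$. A generic tangency is a quadratic tangency unfolding generically in the sense of \cite[Sec.~3]{WZ}.

\subsection{The normal form}

For $a$ in a small complex disc $D$ around any given parameter there are coordinates in which
\begin{equation}\label{eq:nf}
f_a(x,y)=\bigl(\lambda x(1+xyA),\ \mu y(1+xyB)\bigr),\qquad |x|,|y|\le2 .
\end{equation}
Here $A,B$ are bounded holomorphic functions of $(a,x,y)$, and everything is real for real arguments if $\K=\R$.

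To see this, straighten the invariant manifolds and linearize the map on each of them. This gives $f_a=(xF(x,y),yG(x,y))$ with $F(x,0)=\lambda$ and $G(0,y)=\mu$. Now take
$$x\prod_{j\ge0}\frac{F(0,\mu^jy)}{\lambda},\qquad y\prod_{j\geq1}\frac{\mu}{G(\lambda^{-j}x,0)}$$
as new coordinates. Then $F=\lambda$ and $G=\mu$ on both axes, and a rescaling gives (\ref{eq:nf}). We fix $\rho_0<\rho<1$ with $|\mu|,|\lambda|^{-1}\le\rho_0$ on $D$.

The next two lemmas are versions of classical constructions of Shilnikov and of Gavrilov and Shilnikov \cite{GS}.

\begin{lemma}\label{lem:cross}
For large $n$, $a\in D$ and $|x|,|y|<1$ there is a unique orbit $(x_j,y_j)_{j=0}^n$ with $x_n=x$, $y_0=y$, $|x_j|<2|\lambda|^{j-n}$ and $|y_j|<2|\mu|^j$. It is holomorphic in $(a,x,y)$, and uniformly
$$x_j=\lambda^{j-n}x\,(1+O(\rho^n)),\qquad y_j=\mu^jy\,(1+O(\rho^n)).$$
\end{lemma}
\textbf{Proof:} With $A_i=A(a,x_i,y_i)$ and $B_i=B(a,x_i,y_i)$, the orbit equations read
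\begin{equation}\label{eq:prod}
\lambda^{n-j}x_j=x\prod_{j\le i<n}(1+x_iy_iA_i)^{-1},\qquad
\mu^{-j}y_j=y\prod_{0\le i<j}(1+x_iy_iB_i).
\end{equation}
Take the left-hand sides as unknowns in the polydisc of radius $2$. There $|x_iy_i|\le4\rho_0^n$, so the products are $1+O(n\rho_0^n)$. Thus the right-hand sides map this polydisc into the one of radius $3/2$, on which they define a contraction by the Cauchy estimates. \qed

We write $P_n(a,x,y)=x_0$ and $Q_n(a,x,y)=y_n$.

\begin{lemma}\label{lem:double}
Fix $a$. Let $x=\varphi(y)$ be an arc of $W^u(p)$ through $(0,v)$ and $y=\psi(x)$ an arc of $W^s(p)$ through $(w,0)$, where $0<|v|,|w|<1$ and $\varphi,\psi\not\equiv0$. If $\K=\R$, assume that $v,w>0$ and that $\varphi$ and $\psi$ take positive values arbitrarily near $v$ and $w$, respectively. Then for large $n$ the system
\begin{equation}\label{eq:double}
\varphi(y)=P_n(a,x,y),\qquad\psi(x)=Q_n(a,x,y)
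\end{equation}
has a solution, tending to $(w,v)$, for which $(\varphi(y),y)$ is a transverse homoclinic point.
\end{lemma}
\textbf{Proof:} Every solution gives a homoclinic point, and a nondegenerate solution gives a transverse one. By the assumptions, $\varphi=\hat\varphi^k$ and $\psi=\hat\psi^l$, where $\hat\varphi,\hat\psi$ are $\K$-analytic with simple zeros at $v,w$. Near $(w,v)$ the functions $P_n,Q_n$ do not vanish, and in the real case they are positive at real points. So the roots $P_n^{1/k}$, $Q_n^{1/l}$ are holomorphic and tend to $0$. The system $\hat\varphi=P_n^{1/k}$, $\hat\psi=Q_n^{1/l}$ therefore has a nondegenerate solution near $(w,v)$. It is nondegenerate for (\ref{eq:double}) too, since $P_nQ_n\ne0$. \qed

\subsection{Stable leaves}

Consider a transverse homoclinic point which can be continued over a point, or a compact interval, of parameters in $D$. After backward iteration it is $(\alpha,0)$ with $0<|\alpha|<1$. The stable arc through it is
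$$x=\gamma(a,y)=\alpha(a)+\sigma(a)y+O(y^2).$$
We call $\alpha$ its \emph{position} and $\sigma$ its \emph{slope}. For large $n$, solve $x=\gamma(a,Q_n(a,x,y))$ for $x$ and substitute the result into $P_n$. This gives arcs $x=g_n(a,y)$, $|y|<1$, of $W^s(p)$, which we call \emph{leaves}. They are holomorphic in $(a,y)$ on a complex domain independent of $n$, and
\begin{equation}\label{eq:leaf}
g_n(a,y)=\lambda(a)^{-n}\bigl(\alpha(a)+O(\rho^n)\bigr).
\end{equation}

\begin{lemma}\label{lem:regular}
Let $X,Y$ be analytic functions of $(a,\xi)$ near a compact set $C$ on which $X=0$, $|Y|<1$ and the leaves are defined. Then $C$ has a neighborhood in which, for all large $n$, the function $X-g_n(a,Y)$ has nonzero gradient at each of its zeros.
\end{lemma}
\textbf{Proof:} The gradient inequality of \L ojasiewicz \cite{L} gives $c>0$ and $\nu<1$ with $|\nabla X|\ge c|X|^\nu$ near $C$. At a zero we have $|X|\asymp|\lambda|^{-n}$. By (\ref{eq:leaf}) and the Cauchy estimates, the gradient of $g_n(a,Y)$ is $O(n|\lambda|^{-n})=o(|X|^\nu)$. \qed

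\section{Generic unfolding of quadratic tangency as a question of slopes}\label{sec:slopes}

\begin{theorem}\label{thm:fold}
Assume that for $a=a_0$ the saddle $p$ has both a fold and a transverse homoclinic point. Then $a_0$ is an accumulation point of $\G(p)$.
\end{theorem}

The proof uses two lemmas. In both we consider a fold of order $k$ with parameter $a_*\in D$, moved by iteration to a point $(0,v)$ with $|v|<1/2$. The unstable arc is $x=\varphi(a,y)$, and $c=\varphi_a(a_*,v)\neq0$. Symbols $\lambda,\mu,\alpha,\sigma$ without an argument are evaluated at $a_*$.

Near $(a_*,v)$ the zero sets of $\varphi$ and of $\varphi-g_n$ are graphs $a=\theta(y)$ and $a=\theta_n(y)$. We have $\theta_n\to\theta$ on a complex neighborhood of $v$, and $\theta-a_*$ has a zero of order $k$ at $v$.

\begin{lemma}\label{lem:perturb}
For large $n$ the unstable arc and the leaf $g_n$ have a fold of order at most $k$ at a point $(a_n,v_n)\to(a_*,v)$, and
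\begin{equation}\label{eq:an}
a_n-a_*=\lambda^{-n}(\alpha/c+o(1)).
\end{equation}
\end{lemma}
\textbf{Proof:} Let $v_n\to v$ be a critical point of $\theta_n$, chosen to be a local extremum if $\K=\R$. Put $a_n=\theta_n(v_n)$. This is a fold, and its order is at most $k$ because $\theta_n^{(k)}\neq0$ near $v$.

Put $\epsilon_n=|a_n-a_*|+|\lambda(a_n)|^{-n}$. The equation $\varphi_y=\partial_yg_n$ gives $|v_n-v|^{k-1}=O(\epsilon_n)$, so $\varphi(a_*,v_n)=o(\epsilon_n)$. The equation $\varphi=g_n$ now gives $c(a_n-a_*)=\lambda(a_n)^{-n}\alpha+o(\epsilon_n)$. In particular $a_n-a_*$ is exponentially small, so $\lambda(a_n)^n/\lambda^n\to1$. \qed

\begin{lemma}\label{lem:slopes}
Assume that $k\geq3$, that $|\lambda\mu|\ge1$, and that no fold of $p$ with parameter near $a_*$ has order less than $k$. Then the positions and slopes of any two transverse homoclinic points at $a_*$ satisfy
\begin{equation}\label{eq:slopes}
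\left|\frac{\sigma}{\alpha^2}-\frac{\tilde\sigma}{\tilde\alpha^2}\right|\le C_0\left(|\alpha|^{-2}+|\tilde\alpha|^{-2}\right),
\end{equation}
where $C_0$ depends only on the normal form (\ref{eq:nf}).
\end{lemma}
\textbf{Proof:} Take the leaves of the first point and the folds $(a_n,v_n)$ of Lemma~\ref{lem:perturb}. These folds have order exactly $k$. We compute $S_n=\partial_yg_n(a_n,v_n)$ in two ways.

\emph{From the unstable arc.} Let $V(a)$ be the analytic solution of $\partial_y^{k-1}\varphi(a,V)=0$ with $V(a_*)=v$. Since $\partial_y^{k-1}(\varphi-g_n)=0$ at $(a_n,v_n)$, formula (\ref{eq:leaf}) gives $v_n-V(a_n)=o(|\lambda|^{-n})$. Since $k\ge3$, we have $\varphi_{yy}(a_n,V(a_n))=O(|\lambda|^{-n})$. With $\Phi(a)=\varphi_y(a,V(a))$ it follows that
$$S_n=\varphi_y(a_n,v_n)=\Phi(a_n)+o(|\lambda|^{-2n}).$$
By (\ref{eq:leaf}), $S_n=o(|\lambda|^{-n})$, so (\ref{eq:an}) forces $\Phi(a_*)=\Phi'(a_*)=0$. Hence
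\begin{equation}\label{eq:first}
\lambda^nS_n/\alpha^2=c'\lambda^{-n}+o(|\lambda|^{-n}),\qquad c'=\Phi''(a_*)/(2c^2).
\end{equation}

\emph{From the dynamics.} Let $(x_j,y_j)$ be the orbit of $(g_n(a_n,y),y)$ under $f_{a_n}$. By (\ref{eq:an}), the estimates of Lemma~\ref{lem:cross} remain true with $\lambda,\mu$ evaluated at $a_*$. So
$$x_n=\alpha(a_n)+\sigma\mu^ny+o(|\mu|^n),\qquad x_jy_j=\alpha y\lambda^{j-n}\mu^j(1+O(\rho^n)).$$
The assumption $|\lambda\mu|\geq1$ gives $|\lambda^{j-n}\mu^j|\le|\mu|^n$. Put $A_*=A(a_*,0,0)$. For large $n$ the sum $\sum_j|A_j-A_*|$ is bounded by a constant depending only on (\ref{eq:nf}), because $\sum_j(|x_j|+|y_j|)\le4/(1-\rho_0)$ and $n|a_n-a_*|\to0$. Expanding the first product in (\ref{eq:prod}), we get
$$\lambda(a_n)^ng_n(a_n,y)=\alpha(a_n)+\sigma\mu^ny-\alpha^2\omega_ny+R_n(y),\qquad\omega_n=A_*\sum_{j=0}^{n-1}\lambda^{j-n}\mu^j .$$
Here $|R_n|\le C_1|\mu|^n+o(|\mu|^n)$ for complex $|y|<1$, and $C_1$ depends only on (\ref{eq:nf}). Differentiate at $v_n$, and use the Cauchy estimate together with $\omega_n=O(n|\mu|^n)$:
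\begin{equation}\label{eq:second}
\left|\lambda^nS_n/\alpha^2-\mu^n\sigma/\alpha^2+\omega_n\right|\le\left(2C_1|\alpha|^{-2}+o(1)\right)|\mu|^n .
\end{equation}

Since $|\lambda|^{-n}\le|\mu|^n$, formulas (\ref{eq:first}) and (\ref{eq:second}) give
$$\left|\sigma/\alpha^2-\mu^{-n}(\omega_n+c'\lambda^{-n})\right|\le2C_1|\alpha|^{-2}+o(1).$$
Neither $\omega_n$ nor $c'$ depends on the transverse point. Comparing with the same inequality for the second point, we obtain (\ref{eq:slopes}). \qed

\noindent\textbf{Proof of Theorem~\ref{thm:fold}:} Let $I$ be an arbitrarily small open neighborhood of $a_0$ on which the transverse point persists. Let $k$ be the least order of a fold of $p$ with parameter in $I$, and call such folds minimal. If $k=2$, then $\G(p)\cap I$ is infinite by Lemma~\ref{lem:perturb}. We assume $k\ge3$ and contradict (\ref{eq:slopes}).

If some minimal fold has $|\lambda\mu|\neq1$, choose it, and invert the maps if necessary so that $|\lambda\mu|>1$. Otherwise choose any minimal fold. Let $a_*$ be its parameter. In both cases, all minimal folds with parameter near $a_*$ have $|\lambda\mu|\ge1$. Fix the normal form around $a_*$.

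Lemma~\ref{lem:perturb} gives minimal folds $(a_n,v_n)$, with $a_n\ne a_{n+1}$ for large $n$ by (\ref{eq:an}). Their order is $k$, so
$$\theta_n(y)-a_n=(y-v_n)^ke_n(y),\qquad e_n\to e,\quad e(v)\ne0 .$$
Write $\{m,l\}=\{n,n+1\}$. If $\K=\R$, choose the labels so that $a_m-a_l$ has the sign of $e(v)$. Then $\theta_l(y)=a_m$ has two distinct solutions $y',y''\in\K$ tending to $v$. Along a subsequence, $(y'-v_l)/(y''-v_l)$ tends to a $k$-th root of unity $\zeta\ne1$.

At the parameter $a_m$, these solutions are intersections of the unstable arc with the leaf $g_l$. Let $\tau',\tau''$ be the values of $\partial_y(\varphi-g_l)$ there. They equal $-(c+o(1))\theta_l'$ at the respective points. So they are nonzero, they tend to $0$, and $\tau'/\tau''\to\zeta^{k-1}\ne1$.

A fixed backward iterate takes the unstable arc into $\{y=0,\ 0<|x|<1\}$. The images of the two points have positions tending to a common nonzero limit. Their slopes are $(\kappa+o(1))/\tau'$ and $(\kappa+o(1))/\tau''$, where $\kappa\ne0$ is determined by the derivative of this iterate at $(0,v)$. So the left-hand side of (\ref{eq:slopes}) tends to infinity and the right-hand side stays bounded. This contradicts Lemma~\ref{lem:slopes}, applied to the minimal fold at $a_m$. \qed

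\section{How to obtain a generic tangency from topological information?}\label{sec:how}

\subsection{Continuation of homoclinic points}

Let $\K=\R$. The axes of (\ref{eq:nf}) extend to injective analytic parameterizations $u_a,s_a:\R\to M$ of $W^u(p)$ and $W^s(p)$, with $f_a(u_a(\xi))=u_a(\lambda\xi)$ and $f_a(s_a(\eta))=s_a(\mu\eta)$. For a compact interval $J\subset D$ put
$$Z_J=\{(a,\xi,\eta)\in J\times\R^2\ |\ u_a(\xi)=s_a(\eta)\}.$$
This set is closed and invariant under $(a,\xi,\eta)\mapsto(a,\lambda\xi,\mu\eta)$. It is semianalytic, so its connected components are open in it. A \emph{branch} is a component which is the graph of a continuous function on $J$. It is \emph{transverse} if it consists of transverse homoclinic points. By injectivity, different components never share a value of $(a,\xi)$ or of $(a,\eta)$.

\begin{lemma}\label{lem:cont}
Assume that $Z_J$ has a transverse branch and that $p$ has no fold with parameter in $J$. Let $C$ be a compact component of $Z_J$ containing a transverse homoclinic point $(a_1,\xi_1,\eta_1)$. Then there are branches $(a,\xi^n(a),\eta^n(a))$ with $\xi^n(a_1)\to\xi_1$ such that, for each $a\in J$, the sequence $\xi^n(a)$ is bounded and all its limit points are $\xi$-coordinates of points of $C$ over $a$. In particular $C$ projects onto $J$.
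\end{lemma}
\textbf{Proof:} After iterating we may assume that $|\eta|<1/2$ on $C$. Let $C'$ be the projection of $C$ to the $(a,\xi)$-plane. Near $C'$ write $u_a(\xi)=(X,Y)$ in the coordinates (\ref{eq:nf}). As $C$ is open in $Z_J$, there is a compact neighborhood $N$ of $C'$ in $J\times\R$ in which $X$ vanishes only on $C'$.

Take the leaves $g_n$ of the transverse branch, and let $C_n'$ be the zero set of $X-g_n(a,Y)$ in $N$. For large $n$ it lies in any given neighborhood of $C'$. It therefore corresponds to a compact open subset of $Z_J$. By Lemma~\ref{lem:regular} it is the part over $J$ of a nonsingular analytic curve.

By transversality, $C_n'$ has a point over $a_1$ which tends to $(a_1,\xi_1)$ and near which the function $a$ is a coordinate on the curve. Consider the component of this point. A local extremum of $a$ on it would be a fold, so $a$ is strictly monotone along it. The component is compact and can end only over $\partial J$. Hence it is a graph over $J$. \qed

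\subsection{The birth of a homoclinic orbit}

\begin{theorem}\label{thm:birth}
Let $\varphi$ describe a homoclinic tangency of $p$ of finite order at $(a_0,v)$. Assume one of the following.
\begin{description}
\item[1.] $\K=\R$, and for $a$ close to $a_0$ the function $\varphi(a,\cdot)$ has no zero near $v$ on one side of $a_0$ and has a simple zero near $v$ on the other side.
\item[2.] $\K=\C$, and $(a_0,v)$ is an isolated solution of $\varphi=\varphi_y=0$.
\end{description}
Then $a_0$ is an accumulation point of $\G(p)$.
\end{theorem}
\textbf{Proof:} Let $a_0=0$. In the coordinates (\ref{eq:nf}) take points $(0,v)$ and $(w,0)$ on the orbit of tangency, with $|v|,|w|<1/2$. Let $y=\psi(a,x)$ be the stable arc near $(w,0)$. A fixed iterate matches the zeros of $\psi(a,\cdot)$ with those of $\varphi(a,\cdot)$.

In case 2, Lemma~\ref{lem:double} gives a transverse homoclinic point for $a=0$, hence leaves $g_n$. An isolated zero of a holomorphic map $\C^2\to\C^2$ persists under perturbation. So the unstable arc has tangencies with $g_n$ tending to $(0,v)$. Their order is finite, and by Lemma~\ref{lem:regular} they are folds. Theorem~\ref{thm:fold} applies to them.

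In case 1 we may assume that $v,w>0$ and that there are no zeros for $a<0$. Then each of $\varphi,\psi$ has a constant weak sign for $a\le0$. Take $\epsilon>0$ arbitrarily small. By the Weierstrass preparation theorem, a simple zero continues as a simple zero over all of $(0,\epsilon]$. By Theorem~\ref{thm:fold} it suffices to find an interval $J\subset[-\epsilon,\epsilon]$ with a transverse branch and a fold.

Suppose first that $p$ has a transverse homoclinic point for $a=0$. Put $J=[-\epsilon,\epsilon]$. The component of $Z_J$ containing the simple zero is compact and has no point with $a<0$. Lemma~\ref{lem:cont} gives a fold.

Otherwise, by Lemma~\ref{lem:double}, one of $\varphi,\psi$ is nonpositive for $a\le0$. Consider the solutions $(a,x,y)$ of (\ref{eq:double}) with $|a|\le\epsilon$ and $(x,y)$ in a small fixed square around $(w,v)$. Fix $n$ so large that none has $(x,y)$ on the boundary of the square, and that there is a transverse one with $a=\epsilon$ (Lemma~\ref{lem:double}). Since $P_n,Q_n>0$, there are none with $a\le0$. By compactness they all have $a>\epsilon'$ for some $\epsilon'>0$. Put $J=[\epsilon',\epsilon]$. The solutions form a compact subset of $Z_J$, which is open by the uniqueness in Lemma~\ref{lem:cross}. The simple zero is a transverse branch over $J$. Again Lemma~\ref{lem:cont} gives a fold. \qed

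\subsection{Variation of the entropy}

Let $\K=\R$. Let $K_a$ be the union of the relatively compact orbits of $f_a$.

\begin{definition}
The family is \emph{confined} if the following holds over every compact parameter interval. The set $\{(a,z)\,|\,z\in K_a\}$ is compact. Near this set, $f_a$ can be identified with a $C^\infty$ family $F_a$ of diffeomorphisms of a closed surface. Every orbit of $F_a$ which tends to $K_a$ in both directions of time lies in $K_a$.
\end{definition}

Every family on a closed surface is confined. Let $h(a)$ be the topological entropy of $f_a$ on $K_a$, with $h(a)=0$ if $K_a=\emptyset$. A \emph{horseshoe} is an infinite, transitive, locally maximal compact hyperbolic set. For a saddle $p$ of a given map, let $h_p$ be the supremum of the entropies of the horseshoes containing $p$, or $0$ if there are none. Two homoclinically related horseshoes or saddles lie in a common horseshoe, which can be taken near their union with two connecting orbits. In particular, related saddles have the same $h_p$.

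For confined families we use three known facts.
\begin{description}
\item[E1.] \cite{K,N,Y} The function $h$ is continuous. If $h(a)>0$, then $K_a$ carries an ergodic measure of entropy $h(a)$.
\item[E2.] \cite{K}, \cite[Sec.~2]{BCS} If an ergodic measure on $K_a$ has entropy $\chi>0$, then $h_p\ge\chi$ for some saddle $p$.
\item[E3.] \cite{Y} Put $B_n(z,r)=\{z'\,|\,d(f_a^jz,f_a^jz')\le r \mbox{ for } 0\le j\le n\}$. For a compact smooth arc $\Gamma$, $\varepsilon>0$ and all small $r$, there is $C$ such that $f_a^n(\Gamma\cap B_n(z,r))$ has length at most $Ce^{\varepsilon n}$ for all $n\geq 0$ and $z\in K_a$.
\end{description}
The cited results concern closed surfaces and are applied to $F_a$. In E2 one obtains horseshoes near the support of the measure, all homoclinically related, with entropies approaching $\chi$. By confinement they lie in $K_a$ together with their connecting orbits. E1 follows from this and from the joint upper semicontinuity of metric entropy in the $C^\infty$ map and the measure.

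\begin{theorem}\label{thm:entropy}
Let $f_a$ be a confined real analytic family.
\begin{description}
\item[1.] Let $p$ be a saddle of $f_{a_1}$. If $h(a)<h_p$ for parameters $a$ arbitrarily close to $a_1$, then $a_1$ is an accumulation point of $\G(p)$.
\item[2.] Every parameter at which $h$ is not locally constant is an accumulation point of $\G$.
\end{description}
\end{theorem}
\textbf{Proof:} We first derive 2 from 1. Let $h$ be nonconstant on an arbitrarily short compact interval $I$. The set where $h|_I$ is maximal has a boundary point $a_1$ relative to $I$, and $h(a_1)>0$. By E1 and E2, $f_{a_1}$ has a saddle with $h_p=h(a_1)$. Part 1 applies to it.

We now prove 1. Passing to an iterate multiplies $h$ and $h_p$ by the same factor, so our conventions on $p$ apply. Since $h_p>0$, the saddle has a transverse homoclinic point. Suppose that $a_1$ is not an accumulation point of $\G(p)$. By Theorem~\ref{thm:fold}, $p$ has no fold over a compact interval $J$ around $a_1$.

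Consider the four half-lines $\pm\xi>0$, $\pm\eta>0$. For each one that contains a coordinate of a transverse homoclinic point at $a_1$, choose one such point. Shrink $J$ so that the chosen points continue as transverse branches. We shall show that
\begin{equation}\label{eq:goal}
h(a_2)\ge\chi
\end{equation}
whenever $a_2\in J$ and $\chi$ is the entropy of a horseshoe $\Lambda\ni p$ of $f_{a_1}$. As $J$ does not depend on $\Lambda$, this contradicts the hypothesis.

\emph{Step 1: homoclinic points do not escape.} The set $J\times\{(0,0)\}$, the chosen branches and all their iterates are branches. Let $C$ be any other component of $Z_J$ containing a transverse point over $a_1$. Its $\xi$-coordinate cannot cross theirs. So it remains between $\lambda(a)^i\xi_0(a)$ and $\lambda(a)^{i+1}\xi_0(a)$, where $i$ is fixed and $\xi_0$ belongs to a chosen branch. The same holds for $\eta$, with $\mu$ in place of $\lambda$. Hence $C$ is compact.

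These bounds are uniform over all components containing a transverse point over $a_1$. Coordinates which are bounded at $a_1$ are bounded at $a_2$. Those bounded away from $0$ at $a_1$ are bounded away from $0$ at $a_2$. Those small enough at $a_1$ are as small as we wish at $a_2$.

\emph{Step 2: many arcs at $a_1$.} Write $f=f_{a_1}$. Take $\epsilon$ so small that $\Lambda$ has local product structure at scale $\epsilon$ and its largest $(n,10\epsilon)$-separated sets grow at the exponential rate $\chi$. Fix a homoclinic point $q\in\Lambda\cap W^u_{\epsilon/2}(p)$, and a compact interval $E\not\ni0$ around its $\eta$-coordinate. Let $\delta_1$ be small. If $z'\in\Lambda\cap W^s(p)$ has $|\eta|<\delta_1$, then $W^u_\epsilon(z')$ meets $W^s_\epsilon(q)$ at a point of $\Lambda$ with $\eta\in E$.

As $\Lambda$ contains a fixed point, it is mixing. So there is $n_0$ such that any orbit segment in $\Lambda$ of length $n-2n_0$ is $\epsilon$-shadowed, starting at time $n_0$, by a point $z\in\Lambda\cap W^u_\epsilon(p)$ for which $f^nz\in W^s(p)$ has $|\eta|<\delta_1$. Apply this to a largest separated set, and discard $z=p$ if it occurs. We obtain $L_n\ge e^{n(\chi-o(1))}$ points $z$ which are $(n,8\epsilon)$-separated.

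For each $z$, pull back by $f^n$ the arc of $W^u_\epsilon(f^nz)$ joining $f^nz$ to $W^s_\epsilon(q)$. The resulting arc lies in $B_n(z,\epsilon)\cap W^u_{2\epsilon}(p)$. So we have $L_n$ disjoint arcs in a bounded part of $W^u(p)$. Their endpoints lie in $\Lambda$ and are transverse homoclinic points. The $n$-th image of one endpoint has $|\eta|<\delta_1$, and that of the other has $\eta\in E$.

\emph{Step 3: many arcs at $a_2$.} Choose $\delta_1$ small enough. By Step 1, the components of these two images have, over $a_2$, their $\eta$-coordinates in two disjoint compact sets which do not depend on $n$ or on the arc. The images of these sets under $s_{a_2}$ are at a distance $2\delta>0$.

For fixed $n$, use Lemma~\ref{lem:cont} to replace the component of each endpoint by a sufficiently close branch. Branches preserve the order of the $\xi$-coordinates. So at $a_2$ we obtain $L_n$ disjoint subarcs of a compact arc $\Gamma\subset W^u(p)$ which does not depend on $n$. Their endpoints are homoclinic, hence in $K_{a_2}$. The $n$-th images of the two endpoints of each subarc are at least $\delta$ apart.

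\emph{Step 4: counting.} Now let $f=f_{a_2}$. Fix $\varepsilon>0$ and take $r<\delta/2$ as in E3. For large $n$, cover $K_{a_2}$ by at most $e^{n(h(a_2)+\varepsilon)}$ sets $B_n(z,r/2)$ with $z\in K_{a_2}$.

A subarc starting in $B_n(z,r/2)$ must leave $B_n(z,r)$. Its initial piece inside $B_n(z,r)$ therefore has an image under some $f^j$, $j\le n$, of length at least $r/2$. This piece lies in $B_j(z,r)$. By E3, at most $2Ce^{\varepsilon n}/r$ subarcs give the same pair $(z,j)$. Hence
$$L_n\le\frac{2C}{r}(n+1)\,e^{n(h(a_2)+2\varepsilon)}.$$
Letting $n\to\infty$ and then $\varepsilon\to0$ proves (\ref{eq:goal}). \qed

\begin{rem}
For a continuous path of $C^\infty$ diffeomorphisms of a closed surface, the same proof gives a homoclinic tangency, possibly degenerate, arbitrarily near each parameter where $h$ is not locally constant. Indeed, if there is no tangency over $J$, every compact component of $Z_J$ is already a branch. So the approximation in the result of \cite{PS} quoted in the Introduction holds in the $C^\infty$ topology.
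\end{rem}

\section{Application to the H\'enon map.}\label{sec:henon}

We fix $b\ne0$ and regard (\ref{eq:henon}) as a family in $a$. Its orbits are the sequences satisfying $x_n^2=a+bx_{n-1}-x_{n+1}$. For a bounded orbit, real or complex, the number $m=\sup|x_n|$ satisfies
\begin{equation}\label{eq:bound}
m^2\le|a|+(1+|b|)m,\qquad|x_n|^2\ge|a|-(1+|b|)m .
\end{equation}

\subsection{Real parameters.}

The following facts are known.
\begin{description}
\item[H1.] $h(a)\le\log2$ for all $a$ \cite{FM}. For large $a$, the set $K_a$ is a horseshoe of entropy $\log2$ \cite{DN}.
\item[H2.] If $h(a)=\log2$, then every bounded complex orbit is real \cite[Sec.~10]{BLS} and every periodic point is a saddle \cite{BS1}.
\item[H3.] The complex unstable manifold of any saddle has a transverse intersection with the complex stable manifold of any saddle \cite[Sec.~9]{BLS}.
\end{description}
Averaging the recurrence over a long time shows that $K_a=\emptyset$ for $a<-(1-b)^2/4$. So the number
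$$a^*(b)=\inf\{a\ |\ h=\log2\mbox{ on }[a,\infty)\}$$
is finite.

\begin{theorem}\label{thm:henon}
For every real $b\neq0$ the family $a\mapsto H_{a,b}$ has the following properties.
\begin{description}
\item[1.] Generic tangencies accumulate at every $a$ where the entropy is not locally constant. The set $h(\G)$ is dense in $[0,\log2]$.
\item[2.] Every periodic point $p$ of the horseshoe continues as a saddle to a neighborhood of $[a^*(b),\infty)$, and $a^*(b)$ is an accumulation point of $\G(p)$.
\end{description}
\end{theorem}
\textbf{Proof:} We check that the family is confined. On a compact parameter interval take $R$ with $R^2>|a|+(1+2|b|)R$. By (\ref{eq:bound}), $K_a\subset(-R,R)^2$, and $K_a$ is the maximal invariant subset of $[-R,R]^2$. This gives the compactness.

Let $\pi:\R\to(-2R,2R)$ be a smooth diffeomorphism equal to the identity on $[-R,R]$. The embeddings
$$(x,y)\mapsto(\pi(a-x^2+by),x)$$
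agree with $H_{a,b}$ near $K_a$ and map $\Sigma=[-2R,2R]^2$ into itself. By isotopy extension, their restrictions to $\Sigma$ extend to a smooth family $F_a$ on the sphere. By the choice of $R$, the set $\Sigma\cap\{|x|\ge R\}$ is forward invariant. An orbit of $F_a$ tending to $K_a$ in both directions therefore stays in $\Sigma\cap\{|x|<R\}$. It is then a bounded orbit of $H_{a,b}$, as required.

The first claim of part 1 now follows from Theorem~\ref{thm:entropy}. By E1 and H1, each value in $[0,\log2]$ has a nonempty, proper, closed level set. At a boundary point of this set $h$ is not locally constant. By continuity this gives the density.

On $[a^*(b),\infty)$ we have $h=\log2$. There the periodic points are saddles by H2 and are locally bounded, so they continue over the whole half-line and slightly beyond. At $a^*(b)$, E1 and E2 give a saddle $q$ with $h_q=\log2$. The transverse intersections given by H3 have bounded orbits, so they are real by H2. Thus every saddle $p$ is homoclinically related to $q$ in $\R^2$, and $h_p=\log2$. By definition, $h<\log2$ at parameters arbitrarily close to $a^*(b)$. Part 1 of Theorem~\ref{thm:entropy} finishes the proof. \qed

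\subsection{Complex parameters.}

Buzzard, Hruska and Ilyashenko \cite{BHI} excluded persistent tangencies in the full space of polynomial automorphisms of a given degree, by continuing intersections across parameter space. We follow their strategy inside a single line $b=\mathrm{const}$.

\begin{theorem}\label{thm:complex}
Let $b\in\C\setminus\{0\}$. The map $H_{a,b}$ has a homoclinic tangency in $\C^2$ for at most countably many $a\in\C$. If a saddle $p$ has one for $a=a_0$, then $a_0$ is an accumulation point of $\G(p)\subset\C$.
\end{theorem}
\textbf{Proof:} Since $H_{a,b}^{-1}$ is linearly conjugate to $H_{a/b^2,1/b}$, we may assume $|b|\le1$.

There are no tangencies for large $|a|$. Indeed, a tangency gives a nonzero bounded solution of $2x_n\delta_n=b\delta_{n-1}-\delta_{n+1}$. This is impossible when $2\inf|x_n|>1+|b|$, which holds for large $|a|$ by (\ref{eq:bound}).

Let $\Omega$ be a component of the set of pairs $\omega=(a,p)$ such that $p$ is a saddle fixed point of a given iterate of $H_{a,b}$. It is a noncompact Riemann surface with local coordinate $a$. We claim that $a$ is unbounded on $\Omega$. Otherwise $\overline\Omega$ is compact. Since $|b|\le1$, a periodic point with an eigenvalue of modulus greater than $1$ is a saddle, so $|\lambda|\to1$ at $\overline\Omega\setminus\Omega$. As $|\lambda|>1$ on $\Omega$, this contradicts the maximum principle.

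Line bundles on $\Omega$ are trivial. So we can choose eigenvectors, and hence linearizing parameterizations $u_\omega,s_\omega:\C\to\C^2$ of the invariant manifolds, holomorphically in $\omega$. The tangencies form the analytic set
$$T=\{(\omega,\xi,\eta)\in\Omega\times\C^2\ |\ u_\omega(\xi)=s_\omega(\eta),\ \det(u_\omega'(\xi),s_\omega'(\eta))=0\}.$$
There are countably many surfaces $\Omega$. By Theorem~\ref{thm:birth} it therefore suffices to show that $T$ is discrete.

On $T$ put $z=u_\omega(\xi)$ and $W=\|z-p\|^2/|\xi\eta|$. Here $z\neq p$ and $\xi\eta\ne0$, and $\log W$ is plurisubharmonic. Over a compact subset of $\Omega$ the point $z$ is bounded, by (\ref{eq:bound}). So $\|z-p\|\le C\min(1,|\xi|)$ and $\|z-p\|\le C\min(1,|\eta|)$, which gives
\begin{equation}\label{eq:W}
0<W\le\frac{C^2}{\max(1,|\xi|)\max(1,|\eta|)} .
\end{equation}
On an irreducible curve contained in a fibre of $T\to\Omega$, the function $W$ would attain its maximum and so be constant. Such a curve is unbounded, which contradicts (\ref{eq:W}). Hence the fibres are discrete.

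If $T$ is not discrete, it has a one-dimensional component $X$ whose projection to $\Omega$ is locally a finite branched covering. Let $V(\omega)$ be the maximum of $W$ on the fibre of $X$ over $\omega$, and $V(\omega)=0$ if that fibre is empty. By (\ref{eq:W}) the sets $\{W\ge c\}$, $c>0$, are proper over $\Omega$. So the maximum exists and $V$ is upper semicontinuous.

Suppose $V(\omega)>0$, and consider the local sheets of $X$ through a point where the maximum is attained. The maximum of $\log W$ over these sheets is a subharmonic minorant of $\log V$, equal to it at $\omega$. Thus $\log V$ is subharmonic and not identically $-\infty$. It follows that $V>0$ on a dense subset of $\Omega$. This gives tangencies with $|a|$ arbitrarily large, a contradiction. \qed

\section{Application to the forced damped pendulum equation.}\label{sec:pendulum}

Let $T_\beta$ be the time-$2\pi$ map of
\begin{equation}\label{eq:pendulum}
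\ddot x+\beta\dot x+\sin x=\cos t,\qquad\beta>0,
\end{equation}
on the cylinder with coordinates $(x\bmod2\pi,\dot x)$. It was proved with computer assistance in \cite{BCGH} that $T_{0.1}$ has a compact invariant set which factors onto the full shift on three symbols. So $h(0.1)\ge\log3$. This is the only computer assisted result used in our theorems, and it enters only the second sentence below.

\begin{theorem}\label{thm:pendulum}
Generic tangencies of $T_\beta$ accumulate at every $\beta>0$ where the entropy is not locally constant. For every $\chi\in[0,\log3]$ there are distinct parameters $\beta_j\in(0.1,2)$ with a generic tangency such that $h(\beta_j)\to\chi$.
\end{theorem}
\textbf{Proof:} The speed $|\dot x|$ decreases wherever it exceeds $2/\beta$. So $K_\beta\subset\{|\dot x|\le2/\beta\}$, and every larger annulus $\{|\dot x|\le R\}$ is forward invariant. Cutting off the vector field outside such an annulus gives a family on the sphere which shows that $T_\beta$ is confined. Theorem~\ref{thm:entropy} gives the first claim. The second follows as in Theorem~\ref{thm:henon}, once we know that $h(2)=0$.

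We recall the standard argument for this overdamped case. The difference $\delta$ of two distinct solutions of (\ref{eq:pendulum}) with bounded velocities satisfies $\ddot\delta+2\dot\delta+c(t)\delta=0$ with $|c|\le1$. Then $w=e^t\delta$ satisfies $\ddot w=(1-c)w$. If $\delta(t_0)=0$, convexity gives $|w(t)|\ge|\dot w(t_0)|\,|t-t_0|$. Then $|\delta|$ grows exponentially as $t\to-\infty$, which is impossible because $\dot\delta$ is bounded. So $K_2$ projects injectively into the circle, and $T_2$ preserves its cyclic order. Hence $h(2)=0$. \qed

\section{Final notes.}

Our arguments give no numerical enclosure of a particular tangency. For that the method of \cite{WZ} is still needed.

Over $\R$, some hypothesis like that of Theorem~\ref{thm:birth} is necessary. For $b<0$ it follows from \cite{AI} that the family $t\mapsto H_{a^*(b)+t^2,b}$ has a homoclinic tangency only at $t=0$, and this tangency is not generic. We do not know whether an isolated tangency can occur on a real line $b=\mathrm{const}$. Thus the real analogue of the second claim of Theorem~\ref{thm:complex} is not settled here.

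\end{document}
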